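\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\Pr}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\cp}{\operatorname{Cap}}
\newcommand{\lra}{\leftrightarrow}

\title{Nonexistence of geodesics in critical first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K35; secondary 82B43}
\keywords{First-passage percolation, geodesics, critical percolation, explosion}

\begin{document}

\begin{abstract}
It has long been conjectured that in first-passage percolation on $\Z^d$ any two points are almost surely joined by a path of minimal weight, whatever the weight distribution. The open case is that of dimension at least three and a critical density of zero weights. We show that the conjecture is false in every dimension $d\ge11$. It fails for a large class of distributions, including those whose positive weights are exponential or uniform. For these, with probability tending to one, the travel time between two distant points equals the sum of their travel times to infinity, and no finite path attains it.
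\end{abstract}

\maketitle

\section{Introduction}

The question whether optimal routes exist in first-passage percolation goes back to Hammersley and Welsh~\cite{HW}. Wierman and Reh~\cite{WR} proved that on the square lattice they do, for every weight distribution. The same has been conjectured in all dimensions; see~\cite[Section~4.1]{ADH}, and~\cite{Mar} for a recent account. In this paper we disprove the conjecture.

In the model, the edges of the nearest-neighbor lattice $\Z^d$ carry independent nonnegative weights with a common distribution function $F$. The travel time between two points is the infimum of the total weights of the finite paths between them, and a path that attains the infimum is a \emph{geodesic}. Let $p_c$ be the threshold for bond percolation on $\Z^d$. Geodesics were shown to exist by Kesten~\cite{Kes} when $F(0)<p_c$, and by Zhang~\cite{Zh95} when $F(0)>p_c$ and the weights have finite mean. The critical case $F(0)=p_c$ has remained open for all $d\ge3$.

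The difficulty is that a critical model may \emph{explode}, meaning that some infinite path has finite total weight. In the plane this was discovered by Zhang~\cite{Zh99} and characterized by Damron, Lam and Wang~\cite{DLW}. There it does no harm, since circuits of zero weight cut short every long detour. We will see that in high dimensions it is typically strictly faster to travel from one point to another by way of infinity than along any finite path.

\subsection{Existence of geodesics}

Let $\tau_e$ be the weight of the edge $e$. All paths will be self-avoiding, and an infinite path is called a \emph{ray}. Write $T(\Gamma):=\sum_{e\in\Gamma}\tau_e$, and let
\[
T(x,y):=\inf\{T(\Gamma):\Gamma\text{ a finite path from $x$ to $y$}\},\qquad
\rho(x):=\inf\{T(\Gamma):\Gamma\text{ a ray from }x\}.
\]
For sets $A$ and $B$, let $T(A,B)$ be the infimum of $T(x,y)$ over $x\in A$ and $y\in B$. We write $|z|$ for the $\ell^\infty$-norm of $z\in\Z^d$.

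Let $H(t):=\Pr(\tau_e\le t\mid\tau_e>0)$, with $H(\infty)=1$. Our hypothesis on the weights is that, for some $M\ge1$,
\begin{equation}\label{hyp}
F(0)=p_c,\qquad H\text{ is continuous},\qquad H(\lambda t)\le M\lambda H(t)\quad\text{for all }t>0,\ \lambda\ge1.
\end{equation}
The last condition holds if $H$ is concave, and also if $H(t)$ is of order $t^\kappa$ as $t\to0$ for some $\kappa\in(0,1]$. It implies that $H(t)>0$ for $t>0$, and it places no restriction on moments. Thus the positive weights may be exponential or uniform on $[0,1]$, or have any density that is continuous and positive at zero.

\begin{theorem}\label{main}
Let $d\ge11$ and assume~\eqref{hyp}. Then $\rho(0)<\infty$ almost surely, and there are $C<\infty$ and $\gamma>0$ such that for every $z\ne0$, with probability at least $1-C|z|^{-\gamma}$,
\[
T(0,z)=\rho(0)+\rho(z)<T(\Gamma)\qquad\text{for every finite path $\Gamma$ from $0$ to $z$.}
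\]
Moreover, the law of $T(0,z)$ is within total variation distance $C|z|^{-\gamma}$ of the law of $\rho'+\rho''$, where $\rho'$ and $\rho''$ are independent copies of $\rho(0)$.
\end{theorem}

By Markov's inequality and the Borel--Cantelli lemma along dyadic boxes, it follows that the set of points joined to the origin by a geodesic almost surely has density zero.

The convergence in law extends to moments under the weakest possible condition. Let $Y$ be the smallest of the $2d$ weights at the origin.

\begin{corollary}\label{moments}
Let $d\ge11$ and assume~\eqref{hyp}. For every $p>0$,
\[
\E[Y^p]<\infty\quad\Longleftrightarrow\quad\sup_{z\in\Z^d}\E[T(0,z)^p]<\infty,
\]
and in that case $\E[T(0,z)^p]\to\E[(\rho'+\rho'')^p]$ as $|z|\to\infty$.
\end{corollary}

\begin{remark}
Sums of two explosion times are known to arise as limits of weighted distances in random graphs with degrees of infinite variance~\cite{BHK,KL}. In our setting the critical clusters play the part of vertices of high degree. On $\Z^d$, the closest result we know of is the recent proof that the minimal spanning forest is disconnected in high dimensions~\cite{MSF}. That forest describes the limit of infinite disorder, in which a path is judged by its heaviest edges and not by its total weight. We use no result from~\cite{MSF}.
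\end{remark}

\subsection{Travel time estimates}

Our argument resembles the one behind Ahlberg's large deviation bound~\cite[Theorem~4]{Ahl}, which has its roots in the work of Cox and Durrett~\cite{CD}. A travel time is split into two local contributions, one at each endpoint, and a travel time between two large sets. The sets are joined by many alternative routes, all of which must be slow for the middle part to be slow. The endpoints therefore decide the outcome. In~\cite{Ahl} the routes are disjoint cylinders, and what the endpoints decide is the tail of the travel time. At criticality, the endpoints turn out to decide the travel time itself. Cylinders of fixed width are too slow for this purpose. Our routes are the critical clusters attached to the boundary of a set, and we count these by means of a capacity.

The first estimate says that the middle part vanishes, however far apart the sets are.

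\begin{theorem}\label{bulk}
Let $d\ge11$ and assume~\eqref{hyp}. There are $C<\infty$ and $c>0$ such that for all $t>0$ and all finite sets $A,B\subset\Z^d$ with at least $n$ points each,
\[
\Pr\bigl(T(A,B)>t\bigr)\le C\exp\bigl(-cH(t)n^{1/d}\bigr).
\]
\end{theorem}

The second concerns the endpoints. Let $\Bc_t(x):=\{z:T(x,z)\le t\}$, and let $\sigma_n(x)$ be the first time $t$ at which $\Bc_t(x)$ has at least $n$ points. We omit the argument $x$ when $x=0$.

\begin{theorem}\label{remaining}
Let $d\ge11$ and assume~\eqref{hyp}. For every $\alpha\in(0,\frac12-\frac1d)$ there is $C<\infty$ such that for all $n\ge1$ and $\delta>0$,
\[
\Pr\bigl(H(\rho-\sigma_n)>\delta\bigr)\le C(\delta n^\alpha)^{-1/2}.
\]
\end{theorem}

So an edge first met when the ball has $n$ points can be crossed before the explosion only if its weight is very small. We use this to show that the set
\[
\Kc(x):=\{z\in\Z^d:T(x,z)<\rho(x)\}
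\]
is so thin that $\Kc(0)$ and $\Kc(z)$ are unlikely to meet. The criterion for thinness is square summability of the probabilities of visiting a point, which Newman and Stein~\cite{NS} used for invasion percolation. Growth by sprinkling and counts of boundary edges connected to infinity also appear in~\cite{DERST}, and sprinkling of high-dimensional critical clusters in~\cite{GHL}.

\begin{remark}
The assumption $d\ge11$ enters twice. It is the range in which the critical two-point function is known, and we need an exponent $\alpha>4/d$ in Theorem~\ref{remaining}. The existence of geodesics in dimensions $3\le d\le10$ remains open.
\end{remark}

From now on $d\ge11$ and~\eqref{hyp} are assumed. The constants $c,C\in(0,\infty)$ may change from line to line. They depend only on $d$, $F$ and exponents that have been fixed. We write $|A|$ for cardinality, $\Lambda_r(x):=\{z:|z-x|\le r\}$ and $\Lambda_r:=\Lambda_r(0)$. An edge \emph{touches} a set if it has an endpoint in it, and two sets are \emph{separated} if no edge touches both. The set of oriented edges $(u,w)$ with $u\in A$ and $w\notin A$ is denoted by $\partial A$.

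Section~\ref{secprel} contains preliminaries. Theorems~\ref{bulk} and~\ref{remaining} are proved in Sections~\ref{secbulk} and~\ref{secinf}, and the set $\Kc(0)$ is studied in Section~\ref{secthin}. We deduce Theorem~\ref{main} in Section~\ref{secmain} and Corollary~\ref{moments} in Section~\ref{secmom}.

\section{Balls, clusters and growth}\label{secprel}

We first collect the estimates on critical percolation that we need. We then describe the balls $\Bc_t$ before the explosion, and introduce a comparison with exponential weights.

\subsection{Critical clusters}

Call an edge \emph{open} if its weight is zero. We write $x\lra y$ if $x$ and $y$ are joined by an open path, and $\Cc(x)$ for the open cluster of $x$. Let $g(z):=(1+|z|)^{2-d}$. By results of Hara~\cite{Har} and Fitzner and van der Hofstad~\cite{FH}, for $d\ge11$ all open clusters are almost surely finite, and
\begin{equation}\label{twopoint}
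c\,g(z)\le\Pr(0\lra z)\le C\,g(z)\qquad\text{for all }z\in\Z^d.
\end{equation}
We also use the BK inequality~\cite{BK} and the tree-graph inequality~\cite{AN}. The latter bounds the probability that $x_0,\dots,x_m$ lie in one cluster by a sum over the trees with leaves $x_0,\dots,x_m$ and internal vertices of degree three, and over the positions in $\Z^d$ of the internal vertices. The summand is the product of $\Pr(u\lra v)$ over the edges $uv$ of the tree.

For finite $A$ and summable $f\ge0$ we have
\begin{equation}\label{conv}
\|g*\ind_A\|_\infty\le C|A|^{2/d},\qquad (g*g)(z)\le C(1+|z|)^{4-d},
\end{equation}
\begin{equation}\label{interp}
\|g*f\|_2\le C\|f\|_1^{4/d}\|f\|_2^{1-4/d}.
\end{equation}
The bounds~\eqref{conv} are standard. For~\eqref{interp}, split $g$ at radius $r\ge1$. Young's inequality gives $\|g*f\|_2\le Cr^2\|f\|_2+Cr^{2-d/2}\|f\|_1$, and we take $r^{d/2}=\|f\|_1/\|f\|_2$.

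\begin{lemma}\label{regular}
The variable $Z(x):=\sum_{y\in\Cc(x)}g(y-x)$ has finite moments of all orders.
\end{lemma}

\begin{proof}
Expand $\E[Z(0)^m]$ and apply the tree-graph inequality. Root each of the finitely many trees at the leaf $0$. For any other vertex $v$ of the tree, let $f_v(x)$ be the total contribution of $v$ and its descendants when $v$ is placed at $x$. For a leaf, $f_v=g$. If $v$ has children $v'$ and $v''$, then by induction
\[
f_v\le C(g*f_{v'})(g*f_{v''})\le C(g*g)^2\le Cg,
\]
since $8-2d\le2-d$. The whole tree thus contributes at most a multiple of $(g*g)(0)$.
\end{proof}

The next lemma consists of two second moment estimates. Sharper forms of part~(b) are found in~\cite{ASS}.

\begin{lemma}\label{hit}
\textup{(a)} Let $R,k\ge1$ be integers, let $r:=\min\{R,k^{1/4}\}$, and let $Q$ be a set with $|Q|\le r^d/2$. Let $D$ contain each point of $\Lambda_R\setminus Q$ with probability $1/k$, independently of each other and of the weights. Then $\Pr(a\lra D)\ge cr^2/k$ for every $a\in\Lambda_R$.

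\textup{(b)} For every finite set $B$ we have $\Pr(a\lra B)\ge c|B|^{1-4/d}g(a)$ for all but finitely many $a\in\Z^d$. The constant does not depend on $B$.
\end{lemma}

\begin{proof}
(a) Let $N:=|\Cc(a)\cap D\cap\Lambda_r(a)|$. The set $(\Lambda_r(a)\cap\Lambda_R)\setminus Q$ has at least $r^d/2$ points, so $cr^2/k\le\E N\le Cr^2/k$ by~\eqref{twopoint}. The tree-graph inequality and~\eqref{conv} give
\begin{align*}
\E[N(N-1)]&\le Ck^{-2}\sum_vg(a-v)\,(g*\ind_{\Lambda_r(a)})(v)^2\\
&\le Ck^{-2}r^2\,(g*g*\ind_{\Lambda_r(a)})(a)\le Cr^6/k^2\le Cr^2/k.
\end{align*}
Now use $\Pr(N>0)\ge(\E N)^2/\E[N^2]$.

(b) Let $N:=|\Cc(a)\cap B|$, and assume that $B\subset\Lambda_{|a|/4}$. Then $\E N\ge c|B|g(a)$ and
\[
\E[N^2]\le C\sum_vg(a-v)\,(g*\ind_B)(v)^2.
\]
By~\eqref{interp}, the terms with $|v-a|\ge|a|/2$ contribute at most $Cg(a)|B|^{1+4/d}$. The others contribute at most $C|B|^2g(a)^2|a|^2$, which is less than $g(a)$ for large $|a|$. We conclude as in~(a).
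\end{proof}

We will sometimes work in the subgraph induced by a set $\Omega\subseteq\Z^d$. For $A\subset\Omega$, the boundary $\partial A$ then refers to edges of this subgraph. We let $\Cc^A(w)$ be the open cluster of $w$ in $\Omega\setminus A$. Unless otherwise stated, $\Omega=\Z^d$. The following inequality, of Simon--Lieb type, supplies the many routes out of a large set.

\begin{lemma}\label{exits}
Let $A\subset\Omega$ be finite, let $\nu\ge0$ be supported on $A$, and let $D\subset\Omega\setminus A$. Then
\[
\sum_{a\in A}\nu(a)\Pr(a\lra D\text{ in }\Omega)\le C\|g*\nu\|_\infty\sum_{(u,w)\in\partial A}\Pr\bigl(\Cc^A(w)\cap D\ne\varnothing\bigr).
\]
\end{lemma}

\begin{proof}
An open path from $a$ to $D$ leaves $A$ for the last time along some $(u,w)\in\partial A$. The events $\{a\lra u\}$ and $\{\Cc^A(w)\cap D\ne\varnothing\}$ then occur disjointly. Apply the BK inequality and~\eqref{twopoint}, and sum against $\nu$.
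\end{proof}

We will combine this with the random set $D$ of Lemma~\ref{hit}(a), for which
\begin{equation}\label{ghost}
\Pr\bigl(\Cc^A(w)\cap D\ne\varnothing\bigr)\le\frac1k\,\E\min\bigl\{k,\,|(\Cc^A(w)\cap\Lambda_R)\setminus Q|\bigr\}.
\end{equation}

\subsection{Balls before the explosion}\label{secballs}

Consider a sequence of paths from $x$ whose lengths tend to infinity and whose weights have upper limit at most $t$. It has a subsequence that converges to a ray of weight at most $t$. Hence the infimum defining $\rho(x)$ is attained, and $\Bc_t(x)$ is finite if and only if $t<\rho(x)$. In particular, every $z\in\Kc(x)$ is joined to $x$ by a geodesic, and this geodesic lies in $\Bc_{T(x,z)}(x)$.

Since open clusters are finite, every ray has infinitely many edges of positive weight. So if $\rho(x)<\infty$, an optimal ray lies entirely in $\Kc(x)$. It follows, whether or not $\rho(x)$ is finite, that almost surely $\Kc(x)$ is infinite and
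\begin{equation}\label{exhaust}
\sigma_n(x)<\rho(x),\qquad\sigma_n(x)\uparrow\rho(x),\qquad\Kc_n(x):=\Bc_{\sigma_n(x)}(x)\uparrow\Kc(x).
\end{equation}
Each $\Kc_n(x)$ is finite and has at least $n$ points.

Let $A\ni x$ be finite, and let $T_A$ denote travel time along paths inside $A$. Then $\Bc_t(x)=A$ if and only if
\begin{equation}\label{local}
\max_{v\in A}T_A(x,v)\le t\qquad\text{and}\qquad\tau_{uw}>t-T_A(x,u)\quad\text{for all }(u,w)\in\partial A,
\end{equation}
and in that case $T(x,\cdot)=T_A(x,\cdot)$ on $A$. We apply this to the events $\{\Kc_n(x)=A\}$ and $\{\Bc_{T(x,v)}(x)=A\}$, on which $t$ is determined by the weights inside $A$. Given such an event and the weights inside $A$, the remaining weights are independent. Those of $\partial A$ are conditioned as in~\eqref{local}, and those not touching $A$ have their original law.

\subsection{Exponential weights}

Let $\{\xi_e\}$ be independent, with $\Pr(\xi_e=0)=p_c$ and $\Pr(\xi_e>x)=(1-p_c)e^{-x}$ for $x\ge0$. Path weights and travel times for $\xi$ are denoted by $S$. We realize the original weights as $\tau_e=\phi(\xi_e)$, where $\phi(x):=\min\{t\ge0:H(t)\ge1-e^{-x}\}$. Then $\tau_e=0$ exactly when $\xi_e=0$. For every $s>0$ and every finite or infinite path $\Gamma$,
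\begin{equation}\label{compare}
S(\Gamma)\le H(s)/M\quad\Longrightarrow\quad T(\Gamma)\le s.
\end{equation}
Indeed, let $0<x\le H(s)/M$ and $t:=Msx/H(s)\le s$. By~\eqref{hyp} we have $H(t)\ge tH(s)/(Ms)=x$. Hence $\phi(x)\le Msx/H(s)$, and we sum this over $\Gamma$.

For a finite set $A\subset\Omega$, let $\Pr^A$ be the law of $\xi$ conditioned on $\xi_e>0$ for all $e\in\partial A$. It stochastically dominates the unconditioned law. Let $A_t$ be the set of points within $S$-travel time $t$ of $A$ in $\Omega$. By the lack of memory of the exponential law, $(A_t)$ is under $\Pr^A$ a Markov jump process started from $A$, up to the time $\zeta\le\infty$ at which its jumps accumulate. In state $A'$, each $(u,w)\in\partial A'$ rings at rate one and then adds a fresh sample of $\Cc^{A'}(w)$. We call this the \emph{growth process}.

\begin{lemma}\label{occupation}
Let $\Phi$ be an increasing function on finite subsets of $\Omega$, and let $k,\lambda>0$. Assume that
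\[
\sum_{(u,w)\in\partial A'}\E\min\bigl\{k,\,\Phi(A'\cup\Cc^{A'}(w))-\Phi(A')\bigr\}\ge\lambda k
\]
whenever $k\le\Phi(A')<2k$. Then the expected time that the growth process spends in such states is at most $2/\lambda$, whatever its initial state.
\end{lemma}

\begin{proof}
Add up the increments of $\Phi$, each truncated at $k$, over all jumps made from such states. The sum is at most $2k$. Its expectation is at least $\lambda k$ times the expected time spent in these states.
\end{proof}

\section{Travel times between large sets}\label{secbulk}

We let $A$ grow until it occupies a small fraction of a very large box. From then on it has so many routes to $B$ that one of them succeeds quickly.

\begin{proof}[Proof of Theorem~\ref{bulk}]
We may assume that $n\ge16$. Set $\theta:=n^{-1/2}\le1/4$. Choose an integer $R$ so large that $A\cup B\subset\Lambda_R$ and that Lemma~\ref{hit}(b) has at most $\theta R^d/2$ exceptional points. Then choose a finite box $\Omega\supset\Lambda_R$ so large that
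\[
\Pr(a\lra D\text{ in }\Omega)\ge\tfrac12\Pr(a\lra D)\qquad\text{for all $a\in\Lambda_R$ and $D\subset\Lambda_R$.}
\]
Run the growth process in $\Omega$ from any set containing $A$, and let $\Phi(A'):=|A'\cap\Lambda_R|$.

Let $k$ be a power of two with $n/2<k\le\theta R^d$, and suppose that $k\le\Phi(A')<2k$. Set $Q:=A'\cap\Lambda_R$ and $r:=\min\{R,k^{1/4}\}$, so that $|Q|\le r^d/2$. We apply Lemma~\ref{exits} with $\nu=\ind_Q$ and the random set $D$ of Lemma~\ref{hit}(a). The left-hand side is at least $cr^2$, and $\|g*\nu\|_\infty\le Ck^{2/d}$. By~\eqref{ghost}, Lemma~\ref{occupation} applies with $\lambda=cr^2k^{-2/d}$, and
\[
1/\lambda\le C\bigl(k^{2/d-1/2}+k^{2/d}R^{-2}\bigr).
\]
Summing over $k$, we find that the expected time until $\Phi\ge\theta R^d$ is at most $Cn^{2/d-1/2}+C\theta^{2/d}$.

Suppose next that $\Phi(A')\ge\theta R^d$ and $A'\cap B=\varnothing$. We apply Lemma~\ref{exits} with $\nu=\ind_{A'\cap\Lambda_R}$ and $D=B$. By Lemma~\ref{hit}(b) the left-hand side is at least $c\theta R^2n^{1-4/d}$, while $\|g*\nu\|_\infty\le CR^2$. From such a state the process therefore hits $B$ at rate at least $c\theta n^{1-4/d}$.

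Altogether, the expected time to hit $B$ is at most
\[
C\bigl(n^{2/d-1/2}+n^{-1/d}+n^{4/d-1/2}\bigr)\le C_1n^{-1/d},
\]
uniformly over initial sets containing $A$. Markov's inequality and the Markov property give $\Pr(S(A,B)>2\ell C_1n^{-1/d})\le2^{-\ell}$ for every integer $\ell\ge1$. By~\eqref{compare}, $T(A,B)>t$ implies $S(A,B)\ge H(t)/M$, and the theorem follows.
\end{proof}

\section{Travel times to infinity}\label{secinf}

Following the volume, as above, would give the exponent $\frac12-\frac2d$ in Theorem~\ref{remaining}. This exceeds $4/d$ only for $d\ge13$. We do better by following the capacity
\[
\cp(A):=\max\bigl\{2\|\nu\|_1-\langle\nu,g*\nu\rangle:\nu\ge0\text{ supported on }A\bigr\},
\]
which is an increasing function of the finite nonempty set $A$. The maximum is attained, since $\langle\nu,g*\nu\rangle\ge\|\nu\|_2^2$. Fix a maximizer $\nu_A$, and let $A^+:=\{z:(g*\nu_A)(z)>1/2\}$.

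\begin{lemma}\label{capacity}
We have $\|\nu_A\|_1=\cp(A)$, $\|g*\nu_A\|_\infty\le2^{d-2}$, $A\subset A^+$ and $|A^+|\le C\cp(A)^{d/(d-2)}$. Moreover, if $W$ is a finite set disjoint from $A^+$ and $g*\ind_W\le m$ on $W$, then
\[
\cp(A\cup W)\ge\cp(A)+\frac{|W|}{4m}.
\]
\end{lemma}

\begin{proof}
The first-order conditions at a maximizer say that $g*\nu_A\ge1$ on $A$, with equality on the support of $\nu_A$. Hence $A\subset A^+$ and $\cp(A)=\|\nu_A\|_1$. Given $z$, let $z'$ be a nearest point of the support. Then $|z'-y|\le2|z-y|$ for all $y$ in the support, so $(g*\nu_A)(z)\le2^{d-2}(g*\nu_A)(z')=2^{d-2}$. The set $A^+$ is finite, and by~\eqref{conv}
\[
|A^+|/2\le\langle\nu_A,g*\ind_{A^+}\rangle\le C\cp(A)|A^+|^{2/d}.
\]
Finally, the test function $\nu_A+t\ind_W$ shows that $\cp(A\cup W)\ge\cp(A)+t|W|-t^2m|W|$, and we take $t=1/(2m)$.
\end{proof}

\begin{proposition}\label{explosion}
Let $\alpha\in(0,\frac12-\frac1d)$. The growth process in $\Z^d$ satisfies $\E^A[\zeta]\le C|A|^{-\alpha}$ for all finite sets $A$ with sufficiently many points.
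\end{proposition}

\begin{proof}
Choose $\eta>0$ with $(1-\frac2d)(\frac12-\eta)=\alpha$. Let $k$ be a large power of two, and let $B$ be a set with $k\le\cp(B)<2k$. By Lemma~\ref{capacity}, $|B|\le|B^+|\le k^2\le k^{d/4}/2$. Take $R\ge k$ with $B\subset\Lambda_R$. Apply Lemma~\ref{hit}(a) with $Q=B^+$, and Lemma~\ref{exits} with $\nu=\nu_B$. Together with~\eqref{ghost}, they give
\begin{equation}\label{gain}
\sum_{(u,w)\in\partial B}\E\min\bigl\{k,\,|\Cc^B(w)\setminus B^+|\bigr\}\ge ck^{3/2}.
\end{equation}

Given $w$, grow a connected subset of $\Cc^B(w)$ from $w$, one vertex at a time, until it has $k$ points outside $B^+$ or the cluster is exhausted. Let $W$ be the set of its points outside $B^+$. Then $|W|$ equals the minimum in~\eqref{gain}, and $W\subset\Cc(w)\cap\Lambda_{2k^2}(w)$. By Lemma~\ref{regular} and a union bound, outside an event of probability $Ck^{-4}$ we have $Z(x)\le k^\eta$ for all $x\in\Lambda_{2k^2}(w)$. In that case $g*\ind_W\le k^\eta$ on $W$, and by Lemma~\ref{capacity} adding $\Cc^B(w)$ to $B$ raises the capacity by at least $|W|/(4k^\eta)$.

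The exceptional events contribute at most $2d|B|\cdot k\cdot Ck^{-4}\le C$ to the sum in~\eqref{gain}. So Lemma~\ref{occupation} applies with $\Phi=\cp$ and $\lambda=ck^{1/2-\eta}$. Since $\cp(A)\ge c|A|^{1-2/d}$, summing over the powers of two $k>\cp(A)/2$ gives
\[
\E^A[\zeta]\le C\cp(A)^{\eta-1/2}\le C|A|^{-\alpha}.\qedhere
\]
\end{proof}

For general weights the ball $\Bc_t$ is not a Markov process, since its boundary edges have been conditioned to be heavy. We get around this by counting the boundary edges from which infinity is reached quickly. There are many of them, by Proposition~\ref{explosion}. A resampling argument will show that there can be only few if the explosion is late.

\begin{proof}[Proof of Theorem~\ref{remaining}]
We may assume that $\delta<1$ and that $\delta n^\alpha$ is large. Choose $s$ with $H(s)=\delta$, and set
\[
\varepsilon:=\delta/(3M),\qquad\varepsilon':=(\delta n^{-\alpha})^{1/2}\le\varepsilon.
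\]
It suffices to bound $\Pr(\rho>\sigma_n+s)$. For a finite set $A$, call $(u,w)\in\partial A$ an \emph{exit} if some ray from $w$ avoids $A$ and has $S$-weight at most $\varepsilon$. The number $N(A)$ of exits depends only on edges that do not touch $A$.

Let $|A|\ge n$. If $\zeta\le\varepsilon'$, then some ray from $A$ has $S$-weight at most $\varepsilon'$. It leaves $A$ for the last time through an exit $e$ with $\xi_e\le\varepsilon'$. Therefore
\[
\E\bigl[e^{-\varepsilon'N(A)}\bigr]\le\Pr^A(\zeta>\varepsilon')\le Cn^{-\alpha}/\varepsilon'.
\]
The event $\{\Kc_n=A\}$ is independent of $N(A)$, so
\begin{equation}\label{many}
\Pr\bigl(N(\Kc_n)\le1/\varepsilon'\bigr)\le Cn^{-\alpha}/\varepsilon'=C(\delta n^\alpha)^{-1/2}.
\end{equation}
We claim that
\begin{equation}\label{few}
\E\bigl[N(\Kc_n)\ind_{\{\rho>\sigma_n+s\}}\bigr]\le C/\varepsilon.
\end{equation}
By Markov's inequality this gives $\Pr(N(\Kc_n)>1/\varepsilon',\,\rho>\sigma_n+s)\le C\varepsilon'/\varepsilon\le C(\delta n^\alpha)^{-1/2}$. With~\eqref{many}, that proves the theorem.

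To prove~\eqref{few}, fix an oriented edge $e=(u,w)$. Let $D_e$ be the event that $e$ is an exit of $\Kc_n$ and $\rho>\sigma_n+s$. Let $G_e$ be the event that:
\begin{enumerate}
\item[(i)] $T(0,w)>T(0,u)$ and $\varepsilon<\xi_e\le2\varepsilon$;
\item[(ii)] some ray from $0$ consists of a geodesic to $u$, followed by $e$, followed by a tail of $S$-weight at most $\varepsilon$;
\item[(iii)] every ray from $0$ that does not use the edge $\{u,w\}$ has $T$-weight larger than $T(0,u)+s$.
\end{enumerate}
Take a configuration in $D_e$ and replace $\xi_e$ by a value in $(\varepsilon,2\varepsilon]$. Before the change, $T(0,u)\le\sigma_n<T(0,w)$. A path to $u$ or $w$ can use $\{u,w\}$ only as its last edge. Hence $T(0,u)$ is unchanged, a geodesic to $u$ inside $\Kc_n$ remains a geodesic, and (i) and (ii) hold. So does (iii), because the rays in question keep their weights, which are at least $\rho>\sigma_n+s$. Resampling $\xi_e$ thus shows that $\Pr(G_e)\ge c\varepsilon\Pr(D_e)$.

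The events $G_e$ are pairwise disjoint. Indeed, suppose that $G_e$ and $G_{e'}$ both occur, where $e'=(u',w')$ and $T(0,u')\le T(0,u)$. Let $\Gamma'$ be the ray in (ii) for $e'$. Its part after $u'$ has $S$-weight at most $3\varepsilon=H(s)/M$, so $T(\Gamma')\le T(0,u)+s$ by~\eqref{compare}. By (iii) for $e$, the ray $\Gamma'$ uses $\{u,w\}$. This edge is not in the tail of $\Gamma'$, since $\xi_e>\varepsilon$. The vertex $w$ is not on the initial geodesic of $\Gamma'$, since $T(0,w)>T(0,u')$. The only remaining possibility is $e=e'$.

It follows that $\sum_e\Pr(D_e)\le C/\varepsilon$, which is~\eqref{few}.
\end{proof}

Taking $\delta=1/2$ and letting $n\to\infty$ shows that $\rho<\infty$ almost surely.

\section{The set reached before the explosion}\label{secthin}

We now show that two independent copies of $\Kc$, started far apart, are unlikely to meet. Since $d>10$, we may fix exponents with
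\[
\frac4d<\beta<\alpha<\frac12-\frac1d.
\]

\begin{proposition}\label{thin}
Let $\Kc'(0)$ and $\Kc''(z)$ be defined from two independent weight configurations. There is $\gamma>0$ such that, for all $z\ne0$, they are separated with probability at least $1-C|z|^{-\gamma}$.
\end{proposition}

\begin{proof}
Define the \emph{rank} of $v\in\Kc(0)$ as $j(v):=\lfloor\log_2|\Bc_{T(0,v)}|\rfloor$. These balls are nested and connected. So there are fewer than $2^{i+1}$ points of rank $i$, they all lie in $\Lambda_{2^{i+1}}$, and each satisfies $T(0,v)\ge\sigma_{2^i}$.

Let $K\ge1$. Call $v$ \emph{tame} if $v\in\Kc(0)$ and there is a geodesic from $0$ to $v$ each of whose steps $(u,w)$ satisfies
\[
H(\tau_{uw})\le K2^{-\beta j(u)}.
\]
Every step $(u,w)$ of a geodesic to a point of $\Kc(0)$ has $\tau_{uw}\le\rho-T(0,u)\le\rho-\sigma_{2^{j(u)}}$. By Theorem~\ref{remaining},
\begin{equation}\label{alltame}
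\Pr(\text{some point of $\Kc(0)$ is not tame})\le\sum_{i\ge0}\Pr\bigl(H(\rho-\sigma_{2^i})>K2^{-\beta i}\bigr)\le CK^{-1/2}.
\end{equation}

Let $f_i(v):=\Pr(v\text{ is tame and }j(v)=i)$, so that $\|f_i\|_1\le2^{i+1}$. We claim that for every $j\ge0$,
\begin{equation}\label{recursion}
\sum_{i\le j}f_i\le Cg+CK\sum_{i\le j}2^{-\beta i}\,g*f_i.
\end{equation}
Let $v$ be tame with rank at most $j$, and consider a geodesic as in the definition. If all its edges are open, then $0\lra v$, which accounts for the first term. Otherwise, let $(u,w)$ be its last step of positive weight, and let $A:=\Bc_{T(0,u)}$. Then $u$ is tame with some rank $i\le j$, we have $w\notin A$ and $H(\tau_{uw})\le K2^{-\beta i}$, and $v\in\Cc^A(w)$.

Now fix $(u,w)$ and a finite set $A$ with $u\in A$ and $w\notin A$. Condition on $\Bc_{T(0,u)}=A$ and on the weights inside $A$. This determines the rank of $u$ and whether $u$ is tame. Since $t=T(0,u)$ in~\eqref{local}, the only condition imposed on $\tau_{uw}$ is that it be positive. So $H(\tau_{uw})$ is conditionally uniform on $[0,1]$ and independent of $\Cc^A(w)$, which has its original law. The conditional probability that $H(\tau_{uw})\le K2^{-\beta i}$ and $v\in\Cc^A(w)$ is thus at most $CK2^{-\beta i}g(v-u)$. Summing over $A$, $(u,w)$ and $i$ proves~\eqref{recursion}.

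Let $x_j:=\|\sum_{i\le j}f_i\|_2$, which is finite. From~\eqref{recursion} and~\eqref{interp} we obtain
\[
x_j\le C+CK\sum_{i\le j}2^{-(\beta-4/d)i}\,x_j^{1-4/d}\le C+CKx_j^{1-4/d}.
\]
Hence $x_j\le CK^{d/4}$ for all $j$, and $f:=\sum_if_i$ satisfies $\|f\|_2\le CK^{d/4}$.

We also need a bound on $f$ outside $\Lambda_R$, for $R\ge1$. Let $j\to\infty$ in~\eqref{recursion}. If $2^{i+2}\le R$, then $f_i$ is supported in $\Lambda_{R/2}$, and the $\ell^2$-norm of $g*f_i$ outside $\Lambda_R$ is at most $C2^iR^{2-d/2}$. For the other $i$ we use~\eqref{interp} as before. This gives
\[
\|f\ind_{\Z^d\setminus\Lambda_R}\|_2\le CKR^{3-d/2}+CK^{d/4}R^{-(\beta-4/d)}\le CK^{d/4}R^{-(\beta-4/d)}.
\]

We may assume that $|z|>3$. If $\Kc'(0)$ and $\Kc''(z)$ are not separated, then they contain points $v$ and $v'$, respectively, with $|v-v'|\le1$. At least one of $|v|$ and $|v'-z|$ exceeds $|z|/3$. By~\eqref{alltame}, independence and the Cauchy--Schwarz inequality, this has probability at most
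\[
CK^{-1/2}+\sum_{|v-v'|\le1}f(v)f(v'-z)\le CK^{-1/2}+CK^{d/2}|z|^{-(\beta-4/d)}.
\]
It remains to take $\gamma:=(\beta-4/d)/(d+1)$ and $K:=|z|^{2\gamma}$.
\end{proof}

\section{Proof of the nonexistence of geodesics}\label{secmain}

Two lemmas remain, both concerning the event that $\Kc(0)$ and $\Kc(z)$ are separated in a single configuration. The first says that every finite path is then slower than $\rho(0)+\rho(z)$. The second says that finite paths come arbitrarily close to this value.

\begin{lemma}\label{lower}
Almost surely, if $\Kc(0)$ and $\Kc(z)$ are separated, then $T(\Gamma)>\rho(0)+\rho(z)$ for every finite path $\Gamma$ from $0$ to $z$.
\end{lemma}

\begin{proof}
If $e=(u,w)\in\partial\Kc(x)$, then $T(x,u)+\tau_e\ge T(x,w)\ge\rho(x)$. We first rule out equality. A geodesic from $x$ to $u$ and an optimal ray from $x$ both lie in $\Kc(x)$, and so avoid $e$. Equality would therefore mean that $\tau_e=\rho_e(x)-T_e(x,u)>0$, where the subscript indicates that $e$ has been deleted from the lattice. This difference is independent of $\tau_e$, and $F$ has no positive atom. So almost surely the inequality is strict for all $e\in\partial\Kc(x)$.

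It follows that the part of $\Gamma$ up to its first vertex outside $\Kc(0)$ has weight larger than $\rho(0)$. Likewise, the part from its last vertex outside $\Kc(z)$ has weight larger than $\rho(z)$. All edges of the first part touch $\Kc(0)$ and all edges of the second touch $\Kc(z)$, so the two parts have no edge in common.
\end{proof}

\begin{lemma}\label{upper}
Almost surely, if $\Kc(0)$ and $\Kc(z)$ are separated, then $T(0,z)\le\rho(0)+\rho(z)$.
\end{lemma}

\begin{proof}
Fix $t'>0$, and choose $t\in(0,t')$ with $H(t)<H(t')$. Then $q:=\Pr(\tau_e>t)$ is positive.

Let $A$ and $B$ be separated finite sets with at least $n$ points each. A \emph{bridge} is a path from $A$ to $B$ whose inner vertices lie outside $A\cup B$, and whose weight without the first and last edges is at most $t$. Choose, by a fixed rule, a maximal family of bridges with distinct first edges and distinct last edges. Let $m(A,B)$ be its size. The family depends only on edges that do not touch $A\cup B$.

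By maximality, every bridge shares an end edge with a member of the family. If all these end edges have weight larger than $t$, then so has every path from $A$ to $B$. Hence, for each fixed $k$,
\begin{equation}\label{bridges}
\Pr\bigl(m(A,B)\le k\bigr)\le q^{-2k}\,\Pr\bigl(T(A,B)>t/2\bigr).
\end{equation}
By Theorem~\ref{bulk} the right-hand side tends to zero as $n\to\infty$, uniformly in $A$ and $B$.

We apply this with $A=\Kc_n(0)$ and $B=\Kc_n(z)$, on the event that these sets are separated. Given the two sets, the edges not touching them have their original law, so the bound on $m(A,B)$ remains valid. Condition further on all weights except those of $\partial A\cup\partial B$. By~\eqref{local}, the latter are then independent. The weight of $(u,w)\in\partial A$ is conditioned to exceed $\sigma_n(0)-T(0,u)$, and similarly for $\partial B$.

Call a boundary edge \emph{old} if its threshold is larger than $t$. Every old edge touches $\Bc_{\rho(0)-t}(0)\cup\Bc_{\rho(z)-t}(z)$, which is a finite set that does not depend on $n$. By~\eqref{bridges}, the number of bridges in the family with no old end edge therefore tends to infinity in probability. For each of them, both end edges have weight at most $t'$ with conditional probability at least $(H(t')-H(t))^2$, independently of the other bridges. So outside an event whose probability vanishes as $n\to\infty$, either $A$ and $B$ are not separated, or
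\[
T(0,z)\le\sigma_n(0)+3t'+\sigma_n(z)\le\rho(0)+\rho(z)+3t'.
\]
If $\Kc(0)$ and $\Kc(z)$ are separated, then so are $A$ and $B$ for every $n$. Let $n\to\infty$ and then $t'\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Finiteness of $\rho(0)$ was shown in Section~\ref{secinf}. Let $\tau'$ and $\tau''$ be independent weight configurations, and mark the objects defined from them in the same way. Let $\tau$ equal $\tau'$ on the edges touching $\Kc'(0)$, and $\tau''$ on all other edges.

The configuration $\tau$ has the original product law. This is true with $\Kc_n'(0)$ in place of $\Kc'(0)$, because $\{\Kc_n'(0)=A\}$ depends only on edges touching $A$. It then follows for $\tau$ on letting $n\to\infty$.

By~\eqref{exhaust} and~\eqref{local} we have $\Kc(0)=\Kc'(0)$ and $\rho(0)=\rho'(0)$. Suppose that $\Kc'(0)$ and $\Kc''(z)$ are separated, which by Proposition~\ref{thin} has probability at least $1-C|z|^{-\gamma}$. Then $\tau=\tau''$ on all edges touching $\Kc''(z)$, so also $\Kc(z)=\Kc''(z)$ and $\rho(z)=\rho''(z)$. By Lemmas~\ref{lower} and~\ref{upper}, almost surely on this event,
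\[
T(0,z)=\rho(0)+\rho(z)=\rho'(0)+\rho''(z),
\]
and every finite path from $0$ to $z$ has strictly larger weight. Since $\rho'(0)$ and $\rho''(z)$ are independent, the bound on the total variation distance follows as well.
\end{proof}

\section{Moments of travel times}\label{secmom}

We end by showing that the tail of $T(0,z)$ is governed by $Y$, uniformly in $z$. The time constant vanishes when $F(0)=p_c$; see~\cite{Kes}. In this case~\cite[Theorem~4]{Ahl} gives the following. If $\E[Y^p]<\infty$ for some $p>0$, then there is $C<\infty$ such that
\begin{equation}\label{ahlberg}
\Pr\bigl(T(0,v)>x\bigr)\le C\,\Pr(Y>x/C)+Cx^{-p-1}\qquad\text{for all }v\in\Z^d,\ x\ge d|v|.
\end{equation}
Theorem~\ref{bulk} lets us remove the restriction $x\ge d|v|$.

\begin{proof}[Proof of Corollary~\ref{moments}]
Since $T(0,z)\ge Y$ for $z\ne0$, the condition $\E[Y^p]<\infty$ is necessary. Assume that it holds. Let $x$ be large and $r:=\lceil x^{1/(2d)}\rceil$. For $|z|\le5r$ the bound~\eqref{ahlberg} applies directly, so suppose that $|z|>5r$.

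We use Kesten's shells; see~\cite[Section~2]{Kes} or~\cite[Appendix~B]{Ahl}. Fix a large $\bar t$. Call a vertex white if all its edges have weight at most $\bar t$, and black otherwise. Adjoin to $\Lambda_r$ the black clusters adjacent to it, with respect to $\ell^\infty$-adjacency. The exterior boundary of the resulting set is white and connected, and it separates $\Lambda_r$ from infinity. By a Peierls estimate, this shell lies in $\Lambda_{2r}$ with probability at least $1-Ce^{-cr}$. The same holds around $z$.

On this event, a path from $0$ to $3r\mathbf e_1$ meets the first shell, a path from $z$ to $z+3r\mathbf e_1$ meets the second, and a path from $\Lambda_r$ to $\Lambda_r(z)$ meets both. Here $\mathbf e_1$ is the first coordinate vector. Therefore
\[
T(0,z)\le T(0,3r\mathbf e_1)+T(z,z+3r\mathbf e_1)+T\bigl(\Lambda_r,\Lambda_r(z)\bigr)+2\bar t(4r+1)^d.
\]
The last term is at most $x$. By Theorem~\ref{bulk}, the third term is at most $1$ with probability at least $1-Ce^{-cr}$. Applying~\eqref{ahlberg} to the first two terms, we get for all large $x$
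\[
\sup_{z\in\Z^d}\Pr\bigl(T(0,z)>4x\bigr)\le C\,\Pr(Y>x/C)+Cx^{-p-1}.
\]
The family $\{T(0,z)^p\}_{z\in\Z^d}$ is thus uniformly integrable, and the convergence of moments follows from Theorem~\ref{main}.
\end{proof}

\end{document}
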